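\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{example}{Example}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathcal E}
\newcommand{\VV}{\mathcal V}
\newcommand{\Cl}{\mathsf C}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\one}{\mathbf 1}

\title{A path method for logarithmic Sobolev inequalities on cluster spaces, with applications to the Potts model on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

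\begin{abstract}
We develop a path method that derives a logarithmic Sobolev inequality from decay of correlations in the bulk. It requires neither strong spatial mixing nor monotonicity of the dynamics. Configurations with a large cluster are joined, by paths of bounded length, to random terminal configurations of much larger weight. We apply the method to the Glauber dynamics of the ferromagnetic $q$-state Potts model. For every $d\ge2$, $q\ge2$ and $\beta<\beta_c$, we prove a logarithmic Sobolev inequality whose constant is uniform over all tori and all finite subsets of $\Z^d$ with free boundary. Consequently, the spectral gap is bounded below, the mixing time is logarithmic in the volume, and the dynamics on $\Z^d$ is uniformly exponentially ergodic. The threshold $\beta_c$ is sharp. To our knowledge, these results are new whenever $d\ge3$ and $q\ge3$.
\end{abstract}

\noindent\textbf{AMS subject classifications:} 60J27, 60K35, 82C20

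\section{Introduction}

Fix integers $d\ge2$ and $q\ge2$ and an inverse temperature $\beta>0$. Let $V$ be a finite subset of $\Z^d$ or of the torus $\T_n=(\Z/n\Z)^d$, $n\ge3$, and let $E(V)$ be the set of nearest-neighbour edges with both endpoints in $V$. The Potts measure on $\{1,\dots,q\}^V$ is
\[
\pi_V(\sigma)\propto\exp\big(\beta\,|\{xy\in E(V):\sigma_x=\sigma_y\}|\big).
\]
In the \emph{Glauber dynamics}, each site resamples its colour at rate one, according to $\pi_V$ conditioned on all other colours. Up to which value of $\beta$ does this chain reach equilibrium quickly? The expected answer is the critical point $\beta_c=\beta_c(d,q)$ of the static model.

For $f\ge0$ let $\Ent_\pi(f)=\pi(f\log f)-\pi(f)\log\pi(f)$. The Dirichlet form of the dynamics is $\EE_V(f)=\sum_{x\in V}\pi_V(\Var_xf)$, where $\Var_x$ is the variance given all colours except that of $x$. The \emph{logarithmic Sobolev inequality} with constant $K$ states that
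\begin{equation}\label{eq:LSI}
\Ent_{\pi_V}(f^2)\le K\,\EE_V(f)\qquad\text{for all }f.
\end{equation}
It implies that the spectral gap is at least $2/K$. It also controls the total variation distance from any initial state \cite{DSC}:
\begin{equation}\label{eq:TV}
\|P^t(\sigma,\cdot)-\pi_V\|_{\TV}^2\le\tfrac12\,e^{-2t/K}\log\frac1{\pi_V(\sigma)}\le\tfrac12(\log q+\beta d)\,|V|\,e^{-2t/K}.
\end{equation}
The \emph{mixing time} $\tau_V^\varepsilon$ is the first time at which this distance is at most $\varepsilon$ for all $\sigma$. If $K$ does not depend on $V$, then $\tau_V^\varepsilon=O(\log|V|)$.

There are two established routes to results that reach $\beta_c$; see \cite{Martinelli} for background.

The first is \emph{strong spatial mixing}, that is, decay of correlations up to the boundary and uniformly over boundary conditions. It implies \eqref{eq:LSI} \cite{SZ,LY,MO,Cesi}, and it holds for small $\beta$. It is known for all $\beta<\beta_c$ when $d=2$, on squares \cite{MOS,Alexander,BDC}, and when $q=2$ \cite{DSS}. For $q=2$, inequality \eqref{eq:LSI} up to $\beta_c$ is also proved in \cite{BD}. When $d\ge3$, strong spatial mixing does not in general follow from decay in the bulk, because fixed spins can produce order along a surface.

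The second route is \emph{monotonicity}. For a monotone dynamics, decay in the bulk suffices for exponential ergodicity \cite{MO}. This covers the Ising model. It also covers the single-edge dynamics of the random-cluster model for all $\beta<\beta_c$ \cite{HS,GS}. However, the Potts dynamics with $q\ge3$ is not monotone. The comparison in \cite{Ullrich} bounds the gap of a cluster dynamics from below by that of the Glauber dynamics, which is the wrong direction for our question.

This leaves the case $d\ge3$, $q\ge3$. There we are not aware of even a polynomial bound on the mixing time of the Glauber dynamics throughout the range $\beta<\beta_c$. We prove the following.

\smallskip
{\it For all $d\ge2$, $q\ge2$ and $\beta<\beta_c$, the Glauber dynamics of the Potts model satisfies \eqref{eq:LSI} with a constant that does not depend on $V$.}
\smallskip

\noindent The precise statement is Theorem \ref{thm:potts}. Corollaries \ref{cor:mix} and \ref{cor:inf} give the optimal mixing time and the ergodicity of the dynamics on $\Z^d$. Example \ref{ex:sharp} shows that the conclusion fails for every $\beta>\beta_c$.

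Our starting point is the path method of Anderson, Cappelletti, Fan and Kim \cite{ACFK}, which was designed for stochastic reaction networks. In their setting, canonical paths fail because of rare states with large molecule counts. They first move each such state, along a path of bounded length and bounded congestion, to a \emph{terminal state} of much larger stationary weight. The gain in weight then pays for crude estimates elsewhere. In our setting the rare states are those with a large cluster in the Edwards--Sokal representation \cite{ES}. Example \ref{ex:motivation} shows that the obvious terminal states gain weight only when $\beta$ is small. We therefore use random terminal states, which we obtain from the FKG inequality. They show that the Dirichlet form pays for a large cluster in proportion to its size.

We combine this estimate with a recursion over scales in the tradition of \cite{Martinelli,Cesi}. The recursion conditions on whole clusters and never on a surface of spins, so only free boundary conditions occur. Entropy on the Edwards--Sokal space was previously studied in \cite{BCPSV}, under strong spatial mixing. The only input that uses $\beta<\beta_c$ is the sharpness theorem of Duminil-Copin, Raoufi and Tassion \cite{DRT}.

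Section \ref{sec:main} states a path condition on the Edwards--Sokal measure and proves that it implies a logarithmic Sobolev inequality. Section \ref{sec:potts} verifies the condition for $\beta<\beta_c$ and draws the consequences for the Potts model. Two elementary lemmas on entropy are proved in the appendix.

\section{Main analytical results}\label{sec:main}

Section \ref{sec:models} introduces the cluster space and the facts about entropy that we use. Section \ref{sec:theorem} motivates the path condition with an example, and then states and proves the main technical theorem.

\subsection{Models and methods}\label{sec:models}

\subsubsection{The basic model}

As a graph, every finite subset of $\Z^d$ is a subset of a large torus. We therefore take $V\subset\T_n$ throughout, and measure distances in the $\ell^\infty$ metric of the torus.

Let $\Omega_V$ be the set of pairs $\xi=(\sigma,\omega)$, where $\sigma\in\{1,\dots,q\}^V$ and $\omega\subset E(V)$ contains only edges whose endpoints have equal colours. Edges of $\omega$ are \emph{open} and the others are \emph{closed}. With $\lambda=e^\beta-1$, the Edwards--Sokal measure is
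\[
\nu_V(\sigma,\omega)=\frac{\lambda^{|\omega|}}{Z(V)},\qquad Z(V)=\sum_{(\sigma,\omega)\in\Omega_V}\lambda^{|\omega|}.
\]
Its $\sigma$-marginal is $\pi_V$. A \emph{cluster} is a connected component of $(V,\omega)$, together with its open edges and its colour. We write $\Cl_x$ for the cluster of $x$ and $|\Cl_x|$ for its number of vertices. The vertex $x$ is \emph{isolated} if $|\Cl_x|=1$.

We also need \emph{capped} measures. Let $\Omega_{V,m}$ be the set of configurations whose clusters all have at most $m$ vertices. Let $Z_m(V)$ be the corresponding sum, and let $\nu_{V,m}=\nu_V(\,\cdot\mid\Omega_{V,m})$.

The weight of a configuration is a product over its clusters. This gives the following three properties.
\begin{enumerate}[(P1)]
\item Let $X\subset V$, let $Y$ be the collection of clusters that meet $X$, and let $U$ be the set of their vertices. Under $\nu_{V,m}$, given $Y$, the configuration on $V\setminus U$ has law $\nu_{V\setminus U,m}$. The same holds without the cap.
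\item Let $Y$ be the collection of clusters with more than $m$ vertices, and let $U$ be the set of their vertices. Under $\nu_{V,2m}$, given $Y$, the configuration on $V\setminus U$ has law $\nu_{V\setminus U,m}$.
\item For $y\in V$,
\[
\frac{Z(V\setminus\{y\})}{Z(V)}=\frac1q\,\nu_V(y\text{ is isolated})\ge\frac{e^{-2d\beta}}q.
\]
The inequality holds because, given $\sigma$, the monochromatic edges are closed independently with probability $e^{-\beta}$.
\end{enumerate}

A \emph{move at $x$} closes one open edge at $x$ or, if $x$ is isolated, changes the colour of $x$. For a function $F$ of the configuration, set
\[
D_xF(\xi)=\sum_{\xi'}\big(F(\xi)-F(\xi')\big)^2,
\]
where $\xi'$ ranges over the results of the moves at $x$. Moves never enlarge a cluster, so they preserve $\Omega_{V,m}$. Moves and their reversals connect $\Omega_{V,m}$, since one can close all edges and then recolour.

\subsubsection{Methods: decompositions of the entropy}

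Let $\nu$ be a probability measure on a finite set, and let $Y$ be a random variable on that set. Write $\Ent_\nu(f\mid Y)$ for the entropy of $f$ under $\nu(\cdot\mid Y)$. We use the chain rule
\begin{equation}\label{eq:chain}
\Ent_\nu(f)=\nu\big(\Ent_\nu(f\mid Y)\big)+\Ent_\nu\big(\nu(f\mid Y)\big),
\end{equation}
and the tensorization of entropy over product measures \cite{BGL}. We also use that
\begin{equation}\label{eq:varent}
\Var_\nu(F)\le\Ent_\nu(F^2)\qquad\text{for }F\ge0.
\end{equation}
Indeed, if $\nu(F^2)=1$, then $\log F\ge1-1/F$ gives $\Ent_\nu(F^2)\ge2(1-\nu(F))\ge1-\nu(F)^2$.

The next two lemmas are proved in Appendix \ref{app}. The first handles variables that are almost independent.

\begin{lem}\label{lem:indep}
Let $m\ge2$. Suppose that the ratio of the joint law of $Y_1,\dots,Y_m$ under $\nu$ to some product probability measure lies in $[e^{-\varepsilon},e^{\varepsilon}]$ at every point of the product of their ranges. Then, for $f\ge0$,
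\[
\Ent_\nu(f)\le\frac{e^{2\varepsilon}}{m-1}\sum_{r=1}^m\nu\big(\Ent_\nu(f\mid Y_r)\big).
\]
\end{lem}

The second handles a variable that is almost constant.

\begin{lem}\label{lem:rare}
Let $P$ be a strictly positive probability measure on a finite set, and suppose that $P(s_0)\ge1/2$. Then, for every function $g$,
\[
\Ent_P(g^2)\le\sum_{s\ne s_0}P(s)\Big(5+\log\frac1{P(s)}\Big)\big(g(s)-P(g)\big)^2.
\]
\end{lem}

\subsection{Statement and proof of the main technical theorem}\label{sec:theorem}

For $x\in V$ and $\ell\ge0$, let $B_x(\ell)$ be the set of vertices of $V$ within distance $\ell$ of $x$. For $\ell\ge1$, let $E_x(\ell)$ be the set of edges of $E(V)$ with an endpoint in $B_x(\ell-1)$, and let
\[
A_x(\ell)=\{\xi\in\Omega_V:\Cl_x\text{ is not contained in }B_x(\ell-1)\}.
\]
We want to move each configuration in $A_x(\ell)$, by a change near $x$, to a terminal configuration of much larger weight. The following example shows what can go wrong.

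\begin{example}\label{ex:motivation}
Take $\ell=1$, and let the terminal state be obtained by closing all edges at $x$. Suppose that $x$ is isolated in $\xi'$ and that $j$ neighbours of $x$ share its colour. The configurations of $A_x(1)$ that are sent to $\xi'$ have total weight $(e^{\beta j}-1)\nu_V(\xi')$. When $\beta$ is small, this is a large gain.

For larger $\beta$, one might try closing all of $E_x(\ell)$ for a large $\ell$. Suppose that $B_x(\ell)$ is a full box, that it has a single colour in $\xi'$, and that all of $E_x(\ell)$ is closed in $\xi'$. Consider the preimages of $\xi'$ that contain one fixed straight path of length $\ell$ from $x$. Their total weight is
\[
(1-e^{-\beta})^{\ell}\,e^{\beta|E_x(\ell)|}\,\nu_V(\xi'),
\]
and the factor in front tends to infinity with $\ell$. The event $A_x(\ell)$ may be rare, but an empty box is rarer. We therefore let the terminal state be random, so that it can look like a typical configuration of the box. \hfill$\triangle$
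\end{example}

\begin{assumption}\label{ass}
There are $c_0,C_0>0$ such that the following hold for all $n$, all $V\subset\T_n$, all $x\in V$ and all integers $1\le\ell\le n/4$.
\begin{enumerate}
\item (Terminal states.) There is a transition kernel $T_x$ from $A_x(\ell)$ to $\Omega_V$ with two properties. First, $T_x\big((\sigma,\omega),(\sigma',\omega')\big)>0$ only if
\begin{equation}\label{eq:local}
\omega'\subset\omega,\qquad\omega\setminus\omega'\subset E_x(\ell),\qquad\sigma'=\sigma\text{ outside }B_x(\ell-1).
\end{equation}
Second,
\begin{equation}\label{eq:gain}
\sum_{\xi\in A_x(\ell)}\nu_V(\xi)\,T_x(\xi,\xi')\le C_0e^{-c_0\ell}\,\nu_V(\xi')\qquad\text{for all }\xi'\in\Omega_V.
\end{equation}
\item (Screening.) We have
\begin{equation}\label{eq:screen}
1-C_0e^{-c_0\ell}\le\frac{\nu_V(x\text{ is isolated})}{\nu_{B_x(\ell-1)}(x\text{ is isolated})}\le1.
\end{equation}
\hfill$\triangle$
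\end{enumerate}
\end{assumption}

\begin{rem}
Part 1 is modelled on \cite[Assumption 2.2]{ACFK}. For fixed $\ell$, condition \eqref{eq:local} provides the three bounds required there of the paths to terminal states: on their length, on their congestion, and on the ratio of weights along them. Condition \eqref{eq:gain} plays the role of the ratio between the weight of a state and that of its terminal state. Summing it over $\xi'$ gives
\begin{equation}\label{eq:decay}
\nu_V(A_x(\ell))\le C_0e^{-c_0\ell}.
\end{equation}
\hfill$\dagger$
\end{rem}

\begin{thm}\label{thm:main}
Suppose that Assumption \ref{ass} holds. Then there is $K<\infty$ such that, for all $n$, all $V\subset\T_n$ and all $F:\Omega_V\to\mathbb R$,
\begin{equation}\label{eq:main}
\Ent_{\nu_V}(F^2)\le K\sum_{x\in V}\nu_V(D_xF).
\end{equation}
\end{thm}

\begin{proof}
The letter $C$ denotes constants that depend only on $d,q,\beta,c_0,C_0$ and may change from line to line. Put $k=2d+1$. Fix $\ell$ so large that, with $b=(2\ell+1)^d$,
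\begin{equation}\label{eq:ell}
2b^{k+1}C_0e^{-c_0\ell}\le\tfrac12.
\end{equation}
There are finitely many sets $V\subset\T_n$ with $n<4\ell$. Each satisfies \eqref{eq:main} with some constant, because the moves connect $\Omega_V$. We may thus assume that $n\ge4\ell$.

We will prove a weighted inequality for the capped measures, by induction on the cap. The weights record how much of the Dirichlet form has been used at each scale. From now on $m$ and $M$ are powers of two. Define
\[
h_{x,M}=\sum_{y\in B_x(2\ell)}\Big(\frac{|\Cl_y|}M\Big)^k\one_{\{|\Cl_y|\le M\}},\qquad
w_{x,m}=1+\sum_{M=1,2,4,\dots,m}h_{x,M}.
\]
For each $y$, the sum over $M$ is a geometric series with sum at most $2$. Hence
\begin{equation}\label{eq:w}
1\le w_{x,m}\le1+2(4\ell+1)^d,\qquad w_{x,2m}=w_{x,m}+h_{x,2m}.
\end{equation}
Let $K(V,m)$ be the smallest constant such that, for all $F$,
\[
\Ent_{\nu_{V,m}}(F^2)\le K(V,m)\sum_{x\in V}\nu_{V,m}(w_{x,m}D_xF).
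\]
It is enough to test this on $F\ge0$, since $D_x|F|\le D_xF$.

Deleting whole clusters from a configuration can only decrease the weights at the remaining vertices. This has two consequences. First, by tensorization, $K(V,m)$ is at most the maximum of $K(V',m)$ over the connected components $V'$ of the graph $V$. Second, let $\nu$, $Y$ and $U$ be as in (P1) or (P2), with the caps indicated there. Moves at vertices of $V\setminus U$ do not change $Y$, so
\begin{equation}\label{eq:restrict}
\nu\big(\Ent_\nu(F^2\mid Y)\big)\le\Big(\max_UK(V\setminus U,m)\Big)\sum_{x\in V}\nu(w_{x,m}D_xF).
\end{equation}

For $0\le i\le d$, let $\VV_i(m)$ be the family of subsets $V$ of tori $\T_n$, $n\ge4\ell$, with the following property. The projection of each connected component of $V$ on the $j$th coordinate circle has diameter at most $8m^2$ if $j\le i$, and at most $32m^2$ if $j>i$. These families are closed under taking subsets, and $\VV_d(2m)=\VV_0(m)$. Set
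\[
\kappa_i(m)=\sup_{V\in\VV_i(m)}K(V,m).
\]
A connected set $V\in\VV_0(m)$ has
\begin{equation}\label{eq:vol}
|V|\le(65m^2)^d.
\end{equation}
Only finitely many graphs of this size exist up to isomorphism, and $w_{x,m}\ge1$. So each $\kappa_i(m)$ is finite.

Let $V$ satisfy \eqref{eq:vol}. We claim that for all large $m$ and all $W\subset V$,
\begin{equation}\label{eq:tail}
1-\frac{Z_m(W)}{Z(W)}=\nu_W(\text{some cluster has more than }m\text{ vertices})\le\frac1{m\,(65m^2)^d}.
\end{equation}
This is trivial if $m\ge n^d$. Otherwise $r=\lfloor m^{1/d}/4\rfloor$ is at most $n/4$, and $|\Cl_x|>m$ implies $A_x(r)$. The claim then follows from \eqref{eq:decay} and a union bound.

The rest of the proof has four steps. The first contains the path argument.

\medskip\noindent
\textbf{Step 1: Paths to terminal states.} Let $V$ and $M$ be arbitrary, and let $\nu=\nu_{V,M}$. For any $F$, set
\[
S(F)=\sum_{x\in V}\nu\Big(\Big(\frac{|\Cl_x|}M\Big)^kF^2\Big).
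\]
We show that
\begin{equation}\label{eq:hardy}
S(F)\le C\sum_{x\in V}\nu(h_{x,M}D_xF)+2|V|\Big(\frac bM\Big)^k\nu(F^2).
\end{equation}

Outside $A_x=A_x(\ell)$ we have $|\Cl_x|\le b$. These configurations contribute at most $|V|(b/M)^k\nu(F^2)$ to $S(F)$. On $A_x$, we use $F(\xi)^2\le2F(\xi')^2+2(F(\xi)-F(\xi'))^2$ and average over $\xi'$ with respect to $T_x(\xi,\cdot)$. This gives
\[
S(F)\le|V|(b/M)^k\nu(F^2)+2S_1+2S_2,
\]
where
\begin{align*}
S_1&=\sum_x\sum_{\xi\in A_x}\sum_{\xi'}\nu(\xi)T_x(\xi,\xi')\Big(\frac{|\Cl_x(\xi)|}M\Big)^kF(\xi')^2,\\
S_2&=\sum_x\sum_{\xi\in A_x}\sum_{\xi'}\nu(\xi)T_x(\xi,\xi')\Big(\frac{|\Cl_x(\xi)|}M\Big)^k\big(F(\xi)-F(\xi')\big)^2.
\end{align*}

For $\xi,\zeta\in\Omega_{V,M}$, write $\zeta\sim_x\xi$ if they have the same open edges outside $E_x(\ell)$ and the same colours outside $B_x(\ell-1)$. Suppose that $\zeta\sim_x\xi$. Every vertex of $\Cl_x(\xi)$ is joined to $B_x(\ell)$ by an open path that avoids $E_x(\ell)$, and this path is also open in $\zeta$. Hence $|\Cl_x(\xi)|\le b\max_{y\in B_x(\ell)}|\Cl_y(\zeta)|$, and
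\begin{equation}\label{eq:size}
\Big(\frac{|\Cl_x(\xi)|}M\Big)^k\le b^kg_x(\zeta),\qquad\text{where}\quad g_x=\sum_{y\in B_x(\ell)}\Big(\frac{|\Cl_y|}M\Big)^k.
\end{equation}

We first bound $S_1$. Since $\omega'\subset\omega$ in \eqref{eq:local}, the kernel $T_x$ respects the cap. So \eqref{eq:gain} remains true with $\nu$ in place of $\nu_V$. Applying \eqref{eq:size} with $\zeta=\xi'$, and then \eqref{eq:ell}, we obtain
\[
2S_1\le2b^kC_0e^{-c_0\ell}\sum_x\nu(g_xF^2)\le2b^{k+1}C_0e^{-c_0\ell}S(F)\le\tfrac12S(F).
\]

To bound $S_2$, join $\xi$ to $\xi'$ by the following path. Close the edges of $\omega\cap E_x(\ell)$ one at a time. All vertices of $B_x(\ell-1)$ are now isolated; give them their colours in $\sigma'$, one at a time. Finally, open the edges of $\omega'\cap E_x(\ell)$ one at a time.

This path has at most $(4d+1)b$ steps, and each step is a move at a vertex of $B_x(\ell)$ or the reversal of one. Every configuration $\zeta$ on the path has its open edges contained in $\omega$. So $\zeta$ respects the cap, and $\zeta\sim_x\xi$. By Cauchy--Schwarz and \eqref{eq:size},
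\[
\Big(\frac{|\Cl_x(\xi)|}M\Big)^k\big(F(\xi)-F(\xi')\big)^2\le C\sum_{\zeta\sim_x\xi}\ \sum_{y\in B_x(\ell)}g_x(\zeta)\,D_yF(\zeta).
\]
The right-hand side does not depend on $\xi'$. Each $\zeta$ satisfies $\zeta\sim_x\xi$ for at most $C$ configurations $\xi$, and for each of them $\nu(\xi)\le C\nu(\zeta)$. Therefore
\[
S_2\le C\sum_x\sum_{y\in B_x(\ell)}\nu(g_xD_yF)\le C\sum_y\nu(h_{y,M}D_yF),
\]
where we used $g_x\le h_{y,M}$ for $y\in B_x(\ell)$. Absorbing $\frac12S(F)$ into the left-hand side proves \eqref{eq:hardy}.

\medskip\noindent
\textbf{Step 2: Halving the cap.} We show that there is a constant $K_*$ such that, for all large $m$,
\begin{equation}\label{eq:cap}
\kappa_d(2m)\le\Big(1+\frac Cm\Big)\max\{\kappa_0(m),K_*\}.
\end{equation}
Let $V\in\VV_d(2m)=\VV_0(m)$ be connected, let $\nu=\nu_{V,2m}$, and let $F\ge0$. Take $Y$ and $U$ as in (P2), and put $N=|U|$ and $g=\nu(F^2\mid Y)^{1/2}$. By \eqref{eq:chain} and \eqref{eq:restrict},
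\begin{equation}\label{eq:split}
\Ent_\nu(F^2)\le\kappa_0(m)\sum_x\nu(w_{x,m}D_xF)+\Ent_\nu(g^2).
\end{equation}

We apply Lemma \ref{lem:rare} to the law of $Y$, with $s_0$ the empty collection. By \eqref{eq:vol} and \eqref{eq:tail}, we have $\nu(N=0)\ge1/2$ and $\nu(N)\le2/m$. Let $s\ne s_0$ be a value of $Y$, with vertex set $U$ and with $e(s)\le dN$ open edges. Then
\[
\nu(Y=s)=\lambda^{e(s)}\frac{Z_m(V\setminus U)}{Z_{2m}(V)}\ge\frac{\lambda^{e(s)}}2\,\frac{Z(V\setminus U)}{Z(V)}\ge e^{-CN}.
\]
Here we used \eqref{eq:tail}, and then (P3) once for each vertex of $U$. Lemma \ref{lem:rare} now gives
\[
\Ent_\nu(g^2)\le C\,\nu\big(N(g-\nu(g))^2\big).
\]

Put $a=\nu(F)$. The triangle inequality in $L^2(\nu(\cdot\mid Y))$ gives $(g-a)^2\le\nu((F-a)^2\mid Y)$. Taking expectations and using Jensen's inequality, we also get $(\nu(g)-a)^2\le\Var_\nu(F)$. Hence
\[
\Ent_\nu(g^2)\le C\,\nu\big(N(F-a)^2\big)+C\,\nu(N)\Var_\nu(F).
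\]
Now $N\le2^k\sum_x(|\Cl_x|/2m)^k$. So we may apply \eqref{eq:hardy} to $F-a$, with $M=2m$. By \eqref{eq:vol} and the choice $k=2d+1$, we have $|V|(b/2m)^k\le C/m$. Together with \eqref{eq:varent}, this yields
\[
\Ent_\nu(g^2)\le K_*\sum_x\nu(h_{x,2m}D_xF)+\frac Cm\Ent_\nu(F^2)
\]
for a constant $K_*$. Insert this in \eqref{eq:split} and use $w_{x,2m}=w_{x,m}+h_{x,2m}$. We obtain
\[
\Big(1-\frac Cm\Big)\Ent_\nu(F^2)\le\max\{\kappa_0(m),K_*\}\sum_x\nu(w_{x,2m}D_xF),
\]
which proves \eqref{eq:cap}. Note that the weights allow us to take the maximum of the two constants, rather than their sum.

\medskip\noindent
\textbf{Step 3: Shrinking the domain.} We show that, for $1\le i\le d$ and all large $m$,
\begin{equation}\label{eq:slice}
\kappa_{i-1}(m)\le\Big(1+\frac Cm\Big)\kappa_i(m).
\end{equation}
Let $V\in\VV_{i-1}(m)$ be a connected subset of $\T_n$, and let $\nu=\nu_{V,m}$. If $n\le8m^2$, then $V\in\VV_i(m)$ and there is nothing to prove.

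Otherwise, put $j=\lfloor n/4m^2\rfloor\ge2$, and consider the hyperplanes
\[
\{x:x_i=\lfloor an/(jm)\rfloor\},\qquad a=0,\dots,jm-1.
\]
For $r=1,\dots,m$, let $X_r$ be the set of vertices of $V$ that lie on a hyperplane with $a\equiv r\pmod m$. Distinct hyperplanes are at distance at least $4m$. Consecutive hyperplanes with the same residue are at distance at most $n/j+1\le8m^2$. Hence $V\setminus X_r\in\VV_i(m)$ for each $r$.

Let $Y_r$ be the collection of clusters that meet $X_r$, and let $U_r$ be the set of their vertices. Because of the cap, $U_r$ lies within distance $m-1$ of $X_r$. So the sets $U_1,\dots,U_m$ are at mutual distance greater than $2m$, whatever the values of the $Y_r$. Every combination of possible values $s_1,\dots,s_m$ therefore occurs, and
\begin{equation}\label{eq:joint}
\nu(Y_1=s_1,\dots,Y_m=s_m)=\frac{Z_m(V\setminus\bigcup_rU_r)}{Z_m(V)}\prod_{r=1}^m\lambda^{e(s_r)}.
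\end{equation}
By \eqref{eq:tail}, replacing $Z_m$ by $Z$ changes the right-hand side by a factor in $[e^{-C/m},e^{C/m}]$.

We now compare
\[
\frac{Z(V\setminus\bigcup_rU_r)}{Z(V)}\qquad\text{with}\qquad\prod_{r=1}^m\frac{Z(V\setminus U_r)}{Z(V)}.
\]
Order the vertices of $\bigcup_rU_r$, and remove them one at a time using (P3). A vertex $y\in U_r$ contributes $q^{-1}\nu_W(y\text{ is isolated})$ to the first expression, where $W$ is $V$ without all the earlier vertices. It contributes $q^{-1}\nu_{W'}(y\text{ is isolated})$ to the second, where $W'$ is $V$ without the earlier vertices of $U_r$.

The sets $W$ and $W'$ agree within distance $m$ of $y$, and $m\le n/4$. By \eqref{eq:screen} with $\ell=m$, the ratio of the two contributions lies between $1-C_0e^{-c_0m}$ and its reciprocal. By \eqref{eq:vol}, there are at most $(65m^2)^d$ vertices to remove. So the two expressions agree up to a factor in $[e^{-C/m},e^{C/m}]$.

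Thus \eqref{eq:joint} equals a product $\prod_ra_r(s_r)$, up to such a factor. After normalizing this product, we see that Lemma \ref{lem:indep} applies with $\varepsilon=C/m$. Combining it with (P1) and \eqref{eq:restrict} gives
\[
\Ent_\nu(F^2)\le e^{C/m}\,\frac m{m-1}\,\kappa_i(m)\sum_x\nu(w_{x,m}D_xF),
\]
which proves \eqref{eq:slice}.

\medskip\noindent
\textbf{Step 4: Iteration.} By \eqref{eq:cap} and \eqref{eq:slice}, there is $m_0$ such that
\[
\max\{\kappa_d(2m),K_*\}\le\Big(1+\frac Cm\Big)^{d+1}\max\{\kappa_d(m),K_*\}\qquad\text{for }m\ge m_0.
\]
The product of these factors over $m=m_0,2m_0,4m_0,\dots$ converges, and $\kappa_d(m_0)$ is finite. Hence $\sup_{m\ge m_0}\kappa_d(m)<\infty$. Given $V\subset\T_n$, choose $m\ge\max\{m_0,n^d\}$. Then $V\in\VV_d(m)$ and $\nu_{V,m}=\nu_V$. The weights are bounded by \eqref{eq:w}, and \eqref{eq:main} follows.
\end{proof}

\section{Applications to the Potts model}\label{sec:potts}

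We first recall what we need about the random-cluster model. We then construct the terminal states and derive the results announced in the introduction.

\subsection{The random-cluster model and its critical point}

Let $G$ be a finite graph, and let $\partial$ be a possibly empty set of its vertices. The random-cluster measure $\phi_G^\partial$ gives a set of edges $\omega$ a weight proportional to $\lambda^{|\omega|}q^{k^\partial(\omega)}$. Here $k^\partial(\omega)$ is the number of connected components that do not meet $\partial$. The $\omega$-marginal of $\nu_V$ is $\phi_V^\emptyset$. We use two standard facts \cite[Chapters 3 and 4]{Grimmett}.
\begin{enumerate}[(R1)]
\item (FKG inequality.) If $A$ is an increasing event of positive probability, then $\phi_G^\partial(\cdot\mid A)$ stochastically dominates $\phi_G^\partial$.
\item (Comparison.) If $G$ is a subgraph of $G'$ and $\partial\subset\partial'$, then the restriction of $\phi_{G'}^{\partial'}$ to the edges of $G$ stochastically dominates $\phi_G^\partial$.
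\end{enumerate}

Let $\Lambda_\ell=\{-\ell,\dots,\ell\}^d$ and $\partial\Lambda_\ell=\Lambda_\ell\setminus\Lambda_{\ell-1}$. Writing $\leftrightarrow$ for connection by open edges, set
\[
\theta_\ell=\phi_{\Lambda_\ell}^{\partial\Lambda_\ell}(0\leftrightarrow\partial\Lambda_\ell).
\]
The critical point is $\beta_c=\sup\{\beta:\lim_\ell\theta_\ell=0\}$. For $\beta<\beta_c$, the Potts model on $\Z^d$ has a unique Gibbs measure $\pi$, and for $\beta>\beta_c$ it has several \cite{Grimmett}.

\begin{thm}[{\cite[Theorem 1.2]{DRT}}]\label{thm:DRT}
If $\beta<\beta_c$, there is $c>0$ such that $\theta_\ell\le e^{-c\ell}$ for all $\ell\ge1$.
\end{thm}

The theorem is stated in \cite{DRT} for balls in the graph distance. The version for boxes follows by comparison of boundary conditions.

\subsection{Terminal states below the critical point}

\begin{prop}\label{prop:verify}
If $\beta<\beta_c$, then Assumption \ref{ass} holds, with $c_0=c$ and $C_0=q$.
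\end{prop}

\begin{proof}
Fix $V$, $x$ and $\ell\le n/4$. The ball of radius $\ell$ around $x$ in $\T_n$ is a copy of $\Lambda_\ell$. Call the vertices of $B_x(\ell-1)$ \emph{inner}, and those of $B_x(\ell)\setminus B_x(\ell-1)$ \emph{boundary} vertices. For a colour $a$, let $A^a=A_x(\ell)\cap\{\sigma_x=a\}$. We define $T_x$ separately on each $A^a$.

Let $\mathcal D$ consist of the following data:
\begin{itemize}
\item the colours of all vertices that are not inner;
\item the states of all edges outside $E_x(\ell)$;
\item the components of $\omega\cap E_x(\ell)$ that contain a boundary vertex of colour other than $a$, with their open edges.
\end{itemize}
Let $W$ be the set of inner vertices that belong to none of these components. Let $\partial$ be the set of boundary vertices of colour $a$. Let $G$ be the graph with vertex set $W\cup\partial$ whose edges are those of $E_x(\ell)$ with both endpoints in $W\cup\partial$.

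The data $\mathcal D$ determine everything except the colours on $W$ and the edges of $G$. The only constraint on these is that open edges be monochromatic. Therefore, under $\nu_V(\cdot\mid\mathcal D)$, the edges of $G$ have law $\phi_G^\partial$. Given the edges, the components that meet $\partial$ have colour $a$, and the other components have independent uniform colours.

Fix a value of $\mathcal D$ that is compatible with $A^a$. Then $x\in W$, and $A^a$ is the increasing event $\{x\leftrightarrow\partial\}$ in $G$. By (R2),
\[
\nu_V(A^a\mid\mathcal D)\le\theta_\ell.
\]
By (R1) and Strassen's theorem, there is a coupling of $\eta\sim\phi_G^\partial(\cdot\mid A^a)$ and $\eta'\sim\phi_G^\partial$ such that $\eta'\subset\eta$.

Given $\xi\in A^a$, define $\xi'$ as follows. Keep the data $\mathcal D$. Let $\eta$ be the set of open edges of $\xi$ in $G$, and draw $\eta'$ from the coupling given $\eta$. Then colour the components of $\eta'$ by the rule above. This defines $T_x$ on $A^a$, and \eqref{eq:local} holds.

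If $\xi$ has law $\nu_V(\cdot\mid A^a,\mathcal D)$, then $\xi'$ has law $\nu_V(\cdot\mid\mathcal D)$. Hence, with $\mathcal D$ evaluated at $\xi'$,
\[
\sum_{\xi\in A^a}\nu_V(\xi)T_x(\xi,\xi')=\nu_V(A^a\mid\mathcal D)\,\nu_V(\xi')\le\theta_\ell\,\nu_V(\xi').
\]
Summing over $a$ and using Theorem \ref{thm:DRT} gives \eqref{eq:gain}, and with it \eqref{eq:decay}.

It remains to prove \eqref{eq:screen}. The event that $x$ is isolated is decreasing. By (R2), its probability under $\nu_W$ is nonincreasing in $W\ni x$. This gives the upper bound.

For the lower bound, condition on the clusters that meet $V\setminus B_x(\ell-1)$. The vertex $x$ belongs to one of them exactly when $A_x(\ell)$ occurs. Otherwise, by (P1), the rest of the configuration has law $\nu_W$ for some $W$ with $x\in W\subset B_x(\ell-1)$. Thus
\[
\nu_V(x\text{ is isolated})\ge\big(1-\nu_V(A_x(\ell))\big)\,\nu_{B_x(\ell-1)}(x\text{ is isolated}),
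\]
and \eqref{eq:decay} completes the proof.
\end{proof}

\subsection{Rapid mixing of the Glauber dynamics}

We can now prove our main result.

\begin{thm}\label{thm:potts}
Let $d\ge2$, $q\ge2$ and $0<\beta<\beta_c(d,q)$. There is $K=K(d,q,\beta)<\infty$ such that
\[
\Ent_{\pi_V}(f^2)\le K\,\EE_V(f)
\]
for all $f:\{1,\dots,q\}^V\to\mathbb R$, whenever $V$ is a torus $\T_n$, a subset of a torus, or a finite subset of $\Z^d$.
\end{thm}

\begin{proof}
By Proposition \ref{prop:verify}, we may apply Theorem \ref{thm:main} to $F(\sigma,\omega)=f(\sigma)$. Closing an edge does not change $F$. So
\[
D_xF\le\sum_{a=1}^q\big(f(\sigma)-f(\sigma^{x,a})\big)^2,
\]
where $\sigma^{x,a}$ is $\sigma$ with the colour at $x$ set to $a$. Given the other colours, each colour at $x$ has probability at least $e^{-2d\beta}/q$. Hence $\nu_V(D_xF)\le2qe^{2d\beta}\,\pi_V(\Var_xf)$. Since $\Ent_{\nu_V}(F^2)=\Ent_{\pi_V}(f^2)$, the result follows.
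\end{proof}

\begin{cor}\label{cor:mix}
In the setting of Theorem \ref{thm:potts}, the spectral gap of the Glauber dynamics is at least $2/K$. For $\varepsilon\in(0,1/2)$,
\[
\tau_V^\varepsilon\le\frac K2\,\log\frac{(\log q+\beta d)\,|V|}{2\varepsilon^2}.
\]
\end{cor}

\begin{proof}
This follows from Theorem \ref{thm:potts} and \eqref{eq:TV}.
\end{proof}

Thus $O(|V|\log|V|)$ single-site updates suffice. This order is optimal, by the general lower bound of Hayes and Sinclair \cite{HayesSinclair}.

\begin{cor}\label{cor:inf}
Let $\beta<\beta_c$, and let $P_t$ be the semigroup of the Glauber dynamics on $\Z^d$. There is $\gamma>0$ such that, for every local function $f$ and some $C_f<\infty$,
\[
\sup_\sigma|P_tf(\sigma)-\pi(f)|\le C_fe^{-\gamma t}\qquad\text{for all }t\ge0.
\]
In particular, $\pi$ is the only stationary measure.
\end{cor}

\begin{proof}
Let $f$ depend only on the colours in $\Lambda_r$, and let $t\ge1$. We use the finite speed of propagation \cite[Section 3]{Martinelli}. It gives a constant $v$ with the following property. Let $R=r+\lceil vt\rceil$ and $n=2R+3$, and start the dynamics on $\Z^d$ and on $\T_n$ from configurations that agree on $\Lambda_R$. Then the two can be coupled to agree on $\Lambda_r$ at time $t$, except with probability at most $|\Lambda_r|e^{-t}$.

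Combining this with \eqref{eq:TV} on $\T_n$, we obtain for every $\sigma$
\[
|P_tf(\sigma)-\pi_{\T_n}(f)|\le C\|f\|_\infty\big(|\Lambda_r|e^{-t}+n^{d/2}e^{-t/K}\big).
\]
So $\sup P_tf-\inf P_tf\le C_fe^{-\gamma t}$ for any fixed $\gamma<\min\{1,1/K\}$. Since $\pi$ is stationary, $\pi(f)$ lies between $\inf P_tf$ and $\sup P_tf$. The result follows.
\end{proof}

The following standard example shows that the range of $\beta$ cannot be extended past $\beta_c$.

\begin{example}\label{ex:sharp}
Let $\beta>\beta_c$ and $V=\T_n$, and let $f(\sigma)$ be the number of sites of colour $1$. Then $\EE_V(f)\le|V|/4$. Clusters are coloured independently, so
\[
\Var_{\pi_V}(f)=\frac{q-1}{q^2}\,|V|\;\nu_V(|\Cl_0|).
\]
By (R2), $\nu_{\T_n}(|\Cl_0|)\ge\nu_{\Lambda_r}(|\Cl_0|)$ whenever $2r+1<n$. The right-hand side tends to infinity with $r$, because the free random-cluster measure on $\Z^d$ percolates for $\beta>\beta_c$ \cite[Chapter 5]{Grimmett}. Hence the spectral gap on $\T_n$ tends to zero, and \eqref{eq:LSI} cannot hold with a uniform constant. \hfill$\triangle$
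\end{example}

\begin{rem}
Theorem \ref{thm:potts} concerns free and periodic boundary conditions. We do not prove a bound that is uniform over fixed boundary colours, and we do not prove strong spatial mixing. The point $\beta=\beta_c$ is not treated, and the proof gives no useful estimate of $K$ as $\beta\uparrow\beta_c$. \hfill$\dagger$
\end{rem}

\begin{thebibliography}{99}

\bibitem{Alexander} K.~S. Alexander. On weak mixing in lattice models. \emph{Probab. Theory Related Fields}, 110:441--471, 1998.

\bibitem{ACFK} D.~F. Anderson, D.~Cappelletti, W.-T.~L. Fan, and J.~Kim. A new path method for exponential ergodicity of Markov processes on $\Z^d$, with applications to stochastic reaction networks. arXiv:2309.06970, 2023.

\bibitem{BGL} D.~Bakry, I.~Gentil, and M.~Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.

\bibitem{BD} R.~Bauerschmidt and B.~Dagallier. Log-Sobolev inequality for near critical Ising models. \emph{Comm. Pure Appl. Math.}, 77:2568--2576, 2024.

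\bibitem{BDC} V.~Beffara and H.~Duminil-Copin. The self-dual point of the two-dimensional random-cluster model is critical for $q\ge1$. \emph{Probab. Theory Related Fields}, 153:511--542, 2012.

\bibitem{BCPSV} A.~Blanca, P.~Caputo, D.~Parisi, A.~Sinclair, and E.~Vigoda. Entropy decay in the Swendsen--Wang dynamics on $\Z^d$. \emph{Ann. Appl. Probab.}, 32:1018--1057, 2022.

\bibitem{Cesi} F.~Cesi. Quasi-factorization of the entropy and logarithmic Sobolev inequalities for Gibbs random fields. \emph{Probab. Theory Related Fields}, 120:569--584, 2001.

\bibitem{DSC} P.~Diaconis and L.~Saloff-Coste. Logarithmic Sobolev inequalities for finite Markov chains. \emph{Ann. Appl. Probab.}, 6:695--750, 1996.

\bibitem{DSS} J.~Ding, J.~Song, and R.~Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields}, 186:477--492, 2023.

\bibitem{DRT} H.~Duminil-Copin, A.~Raoufi, and V.~Tassion. Sharp phase transition for random-cluster and Potts models via decision trees. \emph{Ann. of Math.}, 189:75--99, 2019.

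\bibitem{ES} R.~G. Edwards and A.~D. Sokal. Generalization of the Fortuin--Kasteleyn--Swendsen--Wang representation and Monte Carlo algorithm. \emph{Phys. Rev. D}, 38:2009--2012, 1988.

\bibitem{GS} R.~Gheissari and A.~Sinclair. Spatial mixing and the random-cluster dynamics on lattices. \emph{Random Structures Algorithms}, 64:490--534, 2024.

\bibitem{Grimmett} G.~Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.

\bibitem{HS} M.~Harel and Y.~Spinka. Finitary codings for the random-cluster model and other infinite-range monotone models. \emph{Electron. J. Probab.}, 27, 2022.

\bibitem{HayesSinclair} T.~P. Hayes and A.~Sinclair. A general lower bound for mixing of single-site dynamics on graphs. \emph{Ann. Appl. Probab.}, 17:931--952, 2007.

\bibitem{HolleyStroock} R.~Holley and D.~Stroock. Logarithmic Sobolev inequalities and stochastic Ising models. \emph{J. Stat. Phys.}, 46:1159--1194, 1987.

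\bibitem{LY} S.-L. Lu and H.-T. Yau. Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics. \emph{Comm. Math. Phys.}, 156:399--433, 1993.

\bibitem{Martinelli} F.~Martinelli. Lectures on Glauber dynamics for discrete spin models. In \emph{Lectures on Probability Theory and Statistics (Saint-Flour, 1997)}, Lecture Notes in Math. 1717, pages 93--191. Springer, 1999.

\bibitem{MO} F.~Martinelli and E.~Olivieri. Approach to equilibrium of Glauber dynamics in the one phase region, I and II. \emph{Comm. Math. Phys.}, 161:447--486 and 487--514, 1994.

\bibitem{MOS} F.~Martinelli, E.~Olivieri, and R.~H. Schonmann. For 2-D lattice spin systems weak mixing implies strong mixing. \emph{Comm. Math. Phys.}, 165:33--47, 1994.

\bibitem{Rothaus} O.~S. Rothaus. Analytic inequalities, isoperimetric inequalities and logarithmic Sobolev inequalities. \emph{J. Funct. Anal.}, 64:296--313, 1985.

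\bibitem{SZ} D.~W. Stroock and B.~Zegarlinski. The logarithmic Sobolev inequality for discrete spin systems on a lattice. \emph{Comm. Math. Phys.}, 149:175--193, 1992.

\bibitem{Ullrich} M.~Ullrich. Comparison of Swendsen--Wang and heat-bath dynamics. \emph{Random Structures Algorithms}, 42:520--535, 2013.

\end{thebibliography}

\appendix

\section{Proofs of Lemmas \ref{lem:indep} and \ref{lem:rare}}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:indep}]
First suppose that $Y_1,\dots,Y_m$ are independent under a measure $\tilde\nu$. By homogeneity and continuity, we may assume that $f>0$ and $\tilde\nu(f)=1$. Put $f_r=\tilde\nu(f\mid Y_r)$. By Jensen's inequality and independence,
\[
\sum_r\Ent_{\tilde\nu}(f_r)=\tilde\nu\Big(f\log\prod_rf_r\Big)\le\Ent_{\tilde\nu}(f)+\log\tilde\nu\Big(\prod_rf_r\Big)=\Ent_{\tilde\nu}(f).
\]
By \eqref{eq:chain}, this is equivalent to
\begin{equation}\label{eq:shearer}
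(m-1)\Ent_{\tilde\nu}(f)\le\sum_r\tilde\nu\big(\Ent_{\tilde\nu}(f\mid Y_r)\big).
\end{equation}

For the general case we use the perturbation argument of Holley and Stroock \cite{HolleyStroock}. Define $\tilde\nu$ by giving $(Y_1,\dots,Y_m)$ the product law in the hypothesis, and keeping the conditional law of $\nu$ given these variables. Then $e^{-\varepsilon}\nu\le\tilde\nu\le e^\varepsilon\nu$. For any variable $Y$, including a constant one,
\[
\nu\big(\Ent_\nu(f\mid Y)\big)=\inf_{u=u(Y)>0}\nu\Big(f\log\frac fu-f+u\Big),
\]
and the integrand is nonnegative. So replacing $\tilde\nu$ by $\nu$ changes each side of \eqref{eq:shearer} by a factor of at most $e^\varepsilon$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rare}]
Let $u=g-P(g)$. Rothaus's inequality \cite{Rothaus} (see also \cite[Lemma 5.1.4]{BGL}) states that
\[
\Ent_P(g^2)\le\Ent_P(u^2)+2P(u^2).
\]
Since $P(s)u(s)^2\le P(u^2)$ for every $s$, it follows that
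\[
\Ent_P(g^2)\le\sum_sP(s)\Big(2+\log\frac1{P(s)}\Big)u(s)^2.
\]
The term $s=s_0$ is at most $3P(s_0)u(s_0)^2$. Since $P(u)=0$, Cauchy--Schwarz gives
\[
P(s_0)u(s_0)^2=\frac1{P(s_0)}\Big(\sum_{s\ne s_0}P(s)u(s)\Big)^2\le\frac{1-P(s_0)}{P(s_0)}\sum_{s\ne s_0}P(s)u(s)^2.
\]
The factor $(1-P(s_0))/P(s_0)$ is at most one, and the lemma follows.
\end{proof}

\end{document}
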